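\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{corr}[subsection]{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\TMF}{TMF}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
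\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\pagestyle{plain}

\title{The Modular functor over the integers and Elliptic cohomology of rational chiral algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a strongly rational vertex operator algebra of central charge $c$ whose non-vacuum modules have positive conformal weights, with least common denominator $N$. We show that the genus one conformal blocks of $V$ extend to a vector bundle on the moduli stack of elliptic curves over $\Z$, whose fiber at the Tate curve is the completed $\K$-theory of the category of $V$-modules. This carries Kitchloo's quantization of the modular functor from loop groups to all such chiral algebras, and from $\C$ to $\Z$. The construction rests on a sharp bound for the denominators of the modular representation. The same bound shows that the global dimension of the category of $V$-modules divides $(N\prod_{p \mid N}p^{1/(p-1)})^c$, with equality in infinitely many cases, and that the number of irreducible modules is at most this number. We deduce a sharp Minkowski type bound for finite $p$-groups of symmetries, and an analog for chiral algebras of the theorem of Frobenius on finite groups.
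\end{abstract}

\maketitle

\tableofcontents

\section{Introduction:}

\medskip
\noindent
The Witten genus has integer coefficients because it is an index in the circle equivariant $\K$-theory of a loop space. It is modular because it is a genus one partition function. Elliptic cohomology accounts for both facts at once, since it lives on the moduli stack $\MM$ of elliptic curves over $\Z$. The first fact concerns the Tate curve, and the second concerns the complex points of $\MM$.

\medskip
\noindent
In \cite{Ki}, Kitchloo proposed to quantize the modular functor of a rational conformal field theory by passing to the $\K$-theory of the representations of its chiral algebra, and to regard the result as a form of elliptic cohomology. He did this over $\C$ for positive energy representations of a loop group, and obtained a theory whose coefficients are the Weyl invariant theta functions. Spong compared that theory with Grojnowski's \cite{G,Sp}, and Luecke gave an integral theory at the Tate curve \cite{Lu}. Following Lurie \cite{L}, Gepner and Meier constructed equivariant elliptic cohomology over all of $\MM$ \cite{GM}. Each of these constructions starts from a compact Lie group. A general chiral algebra comes with no group, and so with no classifying space and no moduli of bundles from which to build a theory over $\Z$.

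\medskip
\noindent
In this article we build the theory from the chiral algebra itself. Let $V$ be a strongly rational vertex operator algebra of central charge $c$. We assume that its non-vacuum modules have positive conformal weights, as they do in a unitary theory, and we let $N$ be the least common denominator of these weights. Two objects are attached to $V$. One is the completed Grothendieck group $\K(V)((q))$ of its category of modules $\CC_V$. The other is the flat bundle of genus one conformal blocks, given by a representation $\rho$ of $\SL_2(\Z)$. We prove that {\em these are the fibers, at the Tate curve and over $\C$, of a unique vector bundle $\EE_V$ on $\MM$} (see theorem \ref{bundle}). No prime is inverted, and the supersingular curves are included. So every elliptic cohomology theory has a version with coefficients in $V$. For a loop group, $\EE_V$ is the bundle of Weyl invariant theta functions over $\Z$ (see theorem \ref{loop}).

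\medskip
\noindent
The difficulty is that $\rho$ has denominators, and one must control them in order to spread the lattice $\K(V)((q))$ away from the cusp. For a positive integer $m$, put
\[ m^\sharp = m \prod_{p \mid m} p^{1/(p-1)}. \]
Our main estimate (see theorem \ref{main}) concerns any $\gamma \in \SL_2(\Z)$, with lower left entry $x$:
\[ (m^\sharp)^{c/2} \, \rho(\gamma) \ \mbox{ has algebraic integer entries, where } m = N/\gcd(x,N). \]
This estimate imposes universal constraints on rational conformal field theories. In Section \ref{size} we show that the global dimension of $\CC_V$, and the number $r$ of irreducible modules, satisfy
\[ \dim \CC_V \ \mbox{ divides } \ (N^\sharp)^c, \qquad \qquad r \leq (N^\sharp)^c. \]
The first relation is an equality for infinitely many $V$, and the exponent in the second is optimal. It follows that only finitely many modular categories arise with $c$ and $N$ bounded. It also follows that a $p$-group of exponent $p^e$ which acts faithfully on a holomorphic theory, with positive twisted sectors, has order at most $p^{ce+c/(2p-2)}$. The $E_8$ and Leech lattice theories attain this bound (see theorem \ref{minkowski}). In Section \ref{frob} we prove that $\CC_V$ satisfies an analog of the theorem of Frobenius, that the number of $p$-elements of a finite group is divisible by the order of a Sylow $p$-subgroup.

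\medskip
\noindent
The closest earlier results on modular categories are Etingof's theorem that $N$ divides $(\dim \CC)^3$ \cite{E}, and the theorem of Bruillard, Ng, Rowell and Wang that $N$ and $\dim \CC$ have the same prime divisors \cite{BNRW}. There is no bound for $\dim \CC$ in terms of $N$ alone, as the powers of a fixed category show. We know of no earlier bound in terms of $N$ and $c$. Our bound on $p$-groups is a finite counterpart of the bound of Dong and Mason on the rank of a current algebra \cite{DM}. Frobenius type theorems for Hopf algebras were formulated by Shimizu, who proved special cases \cite{Sh}. We rely on the congruence property and Galois symmetry of $\rho$, which go back to Coste, Gannon and Bantay \cite{CG,B} and were proved in \cite{NS2,DLN}. The integrality of vector valued modular functions for such $\rho$ was studied in \cite{BG}. The idea that integrality of a modular form at one cusp bounds its denominators at the others is classical; see Deligne and Rapoport \cite[VII.3]{DR}, and \cite{CNS} for newforms of any level. We prove the version we need directly. The new step is to apply it to the characters of $V$, whose leading coefficient is the vacuum, and then to use the Verlinde formula to pass from the vacuum to all of $\K(V)$.

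\medskip
\noindent
Our conventions are as follows. We write $\hh$ for the upper half plane, $q = e^{2\pi i \tau}$, $\zeta_n = e^{2\pi i/n}$, and $\Delta$ for the discriminant. Rational powers of positive numbers are positive. A complex number is {\em integral} if it is an algebraic integer, and {\em $p$-integral} if its product with some integer prime to $p$ is integral. We say that $\alpha$ {\em divides} $\beta$ if $\beta/\alpha$ is integral. The lower left entry of $\gamma \in \SL_2(\Z)$ is always called $x$, and
\[ S = \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}, \quad T = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \quad U_y = S^{-1}T^{-y}S = \begin{pmatrix} 1 & 0 \\ y & 1 \end{pmatrix}. \]

\section{Background on chiral algebras and their modular functors:} \label{back}

\medskip
\noindent
By a {\em chiral algebra} we mean a strongly rational vertex operator algebra $V$ over $\C$: one that is simple, self-dual, of CFT type, rational and $C_2$-cofinite. It has finitely many irreducible modules $M_0 = V, M_1, \ldots, M_{r-1}$. Their conformal weights $h_i$ and the central charge $c$ are rational numbers \cite{DLM}. The characters
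\[ \chi_i(\tau) = \sum_{k \geq 0} \dim (M_i)_{h_i+k} \; q^{h_i + k - c/24} \]
form a column vector $\chi$. We write $e_0, \ldots, e_{r-1}$ for the standard basis of $\C^r$.

\begin{defn} \label{positive}
The {\em conductor} $N$ of $V$ is the least common denominator of the $h_i$. We call $V$ {\em positive} if $h_i > 0$ for all $i \neq 0$. For $\gamma \in \SL_2(\Z)$ we put $m(\gamma) = N/\gcd(x,N)$. Thus $m(\gamma) = 1$ exactly when $\gamma \in \Gamma_0(N)$.
\end{defn}

\noindent
Affine algebras at positive integral level, lattice algebras and the unitary minimal models are all positive.

\medskip
\noindent
Fix a multiple $n$ of $12$ such that all the numbers $n(h_i - c/24)$ are integers. Then $N$ divides $n$. For $u \in (\Z/n)^\times$, let $\sigma_u$ be the automorphism of $\Q(\zeta_n)$ with $\sigma_u(\zeta_n) = \zeta_n^u$, and let $\delta_u = \diag(1,u) \in \GL_2(\Z/n)$. Let $F_i$ be the fusion matrix of $M_i$, so that $F_i e_j$ lists the multiplicities in the fusion product of $M_i$ and $M_j$. These matrices have integer entries, and $F_i e_0 = e_i$ and $F_i e_j = F_j e_i$. We use the following known results.

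\begin{thm} \label{known}
Let $V$ be a chiral algebra.
\begin{enumerate}[(a)]
\item \cite{Z,DLM} The characters converge on $\hh$. The trace functions of the $M_i$ span a representation $\rho : \SL_2(\Z) \to \GL_r(\C)$, with $\chi(\gamma \tau) = \rho(\gamma) \chi(\tau)$. The matrix $t = \rho(T)$ is diagonal, with entries $t_i = e^{2\pi i (h_i - c/24)}$.
\item \cite{H,DLN} The category $\CC_V$ of $V$-modules is modular, with twists $\theta_i = e^{2\pi i h_i}$. The matrix $s = \rho(S)$ is symmetric and unitary, and the entries $s_{0j}$ are real and nonzero. The dimension of $M_j$ is $d_j = s_{0j}/s_{00}$, and $\dim \CC_V := \sum_j d_j^2 = s_{00}^{-2}$. The matrix $s F_i s^{-1}$ is diagonal, with $j$-th entry $s_{ij}/s_{0j}$.
\item \cite{NS2,DLN} The representation $\rho$ is trivial on $\Gamma(n)$ and scalar on $\Gamma(N)$, and has entries in $\Q(\zeta_n)$. For $u \in (\Z/n)^\times$, the element $\diag(u,u^{-1})$ of $\SL_2(\Z/n)$ acts by a signed permutation matrix, and $\sigma_u(\rho(\gamma)) = \rho(\delta_u^{-1} \gamma \, \delta_u)$.
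\end{enumerate}
\end{thm}

\begin{claim} \label{cosets}
\begin{enumerate}[(i)]
\item If $\gamma \in \Gamma_0(N)$, then $\rho(\gamma)$ is a monomial matrix whose nonzero entries are roots of unity.
\item Every $\gamma \in \SL_2(\Z)$ lies in $\Gamma_0(N) \, U_y \, \Gamma_0(N)$ for some $y$ with $m(U_y) = m(\gamma)$.
\item We have $\rho(U_y) = s^{-1}t^{-y}s = \sum_i \rho(U_y)_{i0} \, F_i$.
\end{enumerate}
\end{claim}

\begin{proof}
(i) Units modulo $N$ lift to units modulo $n$. So, modulo $n$, the element $\gamma$ is a product of some $\diag(u,u^{-1})$, a power of $T$, and an element of $\Gamma(N)$. The last of these acts by a scalar of finite order. Now apply theorem \ref{known}.

\smallskip
\noindent
(ii) Let $\alpha$ be the upper left entry of $\gamma$. Since $\gcd(\alpha,x) = 1$, there is an integer $k$ for which $\alpha + kx$ is prime to $N$. Choose $y$ with $y(\alpha + kx) \equiv x \bmod N$. Then $U_{-y} T^k \gamma \in \Gamma_0(N)$ and $\gcd(y,N) = \gcd(x,N)$.

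\smallskip
\noindent
(iii) The matrix $X = s^{-1}t^{-y}s$ commutes with every $F_j$, by theorem \ref{known}(b). Hence $X e_j = F_j X e_0 = \sum_i X_{i0} F_j e_i = \sum_i X_{i0} F_i e_j$.
\end{proof}

\section{The denominators of the modular functor:} \label{denominators}

\medskip
\noindent
We shall compare the characters with a modular form on $\Gamma_0(N)$ that vanishes only at the cusp $\infty$. Let $\mu$ and $\varphi$ be the functions of M\"obius and Euler, and put
\[ \Psi(\tau) = \prod_{d \mid N} \Delta(d\tau)^{d \, \mu(N/d)}. \]
This has weight $12 \varphi(N)$, has rational Fourier coefficients, and has no zeros on $\hh$. We write $\Psi|\gamma$ for the action of $\gamma$ in this weight.

\begin{claim} \label{eta}
Let $\gamma \in \SL_2(\Z)$ and $m = m(\gamma)$. Then
\[ \Psi|\gamma = (m^\sharp)^{-12\varphi(N)} \, q^{e} \, \psi, \]
where $\psi$ is a unit of $\Z[\zeta_N][[q^{1/N}]]$ whose constant term is a root of unity, and $e$ is an integer that vanishes when $m > 1$.
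\end{claim}

\begin{proof}
For $d \mid N$ put $g_d = \gcd(x,d)$. We may write
\[ \begin{pmatrix} d & 0 \\ 0 & 1 \end{pmatrix} \gamma = \gamma' \begin{pmatrix} g_d & y \\ 0 & d/g_d \end{pmatrix}, \qquad \gamma' \in \SL_2(\Z), \quad y \in \Z. \]
So $\gamma$ carries $\Delta(d\tau)$ to $(g_d/d)^{12} \Delta((g_d^2 \tau + g_d y)/d)$. By the product formula for $\Delta$, we get $\Psi|\gamma = \kappa \, q^e \psi$ with $\psi$ as stated, where
\[ e = \sum_{d \mid N} \mu(N/d) \, g_d^2, \qquad \kappa = \prod_{d \mid N} (g_d/d)^{12 \, d \, \mu(N/d)}. \]
The sum $e$ is the product, over the prime powers $p^a$ exactly dividing $N$, of the numbers $\gcd(x,p^a)^2 - \gcd(x,p^{a-1})^2$. It therefore vanishes unless $N \mid x$.

\smallskip
\noindent
To compute $\kappa$, fix a prime $p \mid N$. Write $N = p^a N'$ with $p \nmid N'$, and $\gcd(x,p^a) = p^b$. If $b = a$, no $d/g_d$ is divisible by $p$. If $b < a$, the exponent of $p$ in $\kappa$ is
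\[ -12 \varphi(N') \big( p^a (a-b) - p^{a-1}(a-1-b) \big) = -12 \varphi(N) \Big( a - b + \frac{1}{p-1} \Big). \]
Since $a-b$ is the exponent of $p$ in $m$, this gives $\kappa = (m^\sharp)^{-12\varphi(N)}$.
\end{proof}

\noindent
The next claim is an arithmetic form of the maximum principle.

\begin{claim} \label{residue}
Let $f$ be a modular function for $\Gamma(n)$, holomorphic on $\hh$ and meromorphic at the cusps. Assume that the expansion of $f \circ \gamma$ has coefficients in $\Z[\zeta_n]$ when $\gamma \in \Gamma_0(N)$, and that $f$ is finite at the cusp $\gamma \infty$ when $\gamma \notin \Gamma_0(N)$. Then $f(\gamma \infty)$ is integral for every $\gamma \notin \Gamma_0(N)$.
\end{claim}

\begin{proof}
Fix $\gamma \notin \Gamma_0(N)$. The cusps $\gamma\infty$ and $\infty$ of $X(n)$ are distinct. We recall Hecke's description of the Eisenstein series of weight two for $\Gamma(n)$ (see \cite[\S 4.6]{DS}). They are spanned by the $n$-division values of $(2\pi i)^{-2}\wp$, whose expansions at all cusps have coefficients in $\Q(\zeta_n)$ with bounded denominators. Their constant terms at the cusps are arbitrary, subject only to having sum zero.

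\smallskip
\noindent
So there is such a series $E$ with constant term $1$ at $\gamma\infty$, with constant term $-1$ at $\infty$, and with constant term $0$ at all other cusps. It is a $\Q(\zeta_n)$-linear combination of division values. Hence there is an integer $D>0$ such that the expansions of $DE$ at all cusps have coefficients in $\Z[\zeta_n]$.

\smallskip
\noindent
For $k \geq 1$, apply the residue theorem to $f^k E \, d\tau$ on $X(n)$. All cusps have the same width, so the constant terms of $f^k E$ at the cusps add up to zero. The cusp $\gamma \infty$ contributes $f(\gamma\infty)^k$. The other cusps outside $\Gamma_0(N) \infty$ contribute nothing, because $f$ is finite there and $E$ vanishes. Each cusp in $\Gamma_0(N)\infty$ contributes an element of $D^{-1}\Z[\zeta_n]$. Therefore
\[ f(\gamma\infty)^k \in D^{-1} \Z[\zeta_n] \quad \mbox{for all } k \geq 1. \]
The ring $\Z[f(\gamma\infty)]$ is thus a finitely generated abelian group, which proves the claim.
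\end{proof}

\noindent
We now apply this to the characters. Positivity is not needed for the first step.

\begin{claim} \label{leading}
Let $V$ be a chiral algebra. Put $h = \min_i h_i$ and $\tilde{c} = c - 24h$, and let $w \in \Z^r$ be the vector with entries $w_i = \dim (M_i)_h$. Then $\tilde{c} \geq 0$, and for every $\gamma \in \SL_2(\Z)$ the vector
\[ (m(\gamma)^\sharp)^{\tilde{c}/2} \, \rho(\gamma) \, w \]
has integral entries.
\end{claim}

\begin{proof}
By theorem \ref{known}(a), we have
\begin{equation} \label{lead}
\chi(\gamma\tau) = \rho(\gamma) w \; q^{-\tilde{c}/24} + \mbox{higher powers of } q.
\end{equation}
If $\tilde{c}$ were negative, then $\chi_0$ would be a holomorphic function on $X(n)$ vanishing at the cusps, and so would be zero. Hence $\tilde{c} = A/B$ with integers $A \geq 0$ and $B \geq 1$. For $\gamma \in \Gamma_0(N)$ the assertion follows from claim \ref{cosets}(i).

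\smallskip
\noindent
Fix an index $i$, and consider
\[ f = \big( \chi_i^{24B} \, \Delta^A \big)^{\varphi(N)} \, \Psi^{-A}. \]
This has weight zero, is invariant under $\Gamma(n)$, and is holomorphic on $\hh$. If $\gamma \in \Gamma_0(N)$, then $\chi_i \circ \gamma$ is a root of unity times another character, by claim \ref{cosets}(i). Characters have integer coefficients. Together with claim \ref{eta}, this shows that $f \circ \gamma$ has coefficients in $\Z[\zeta_n]$.

\smallskip
\noindent
Now let $\gamma \notin \Gamma_0(N)$ and $m = m(\gamma)$. By (\ref{lead}) and claim \ref{eta}, the function $f$ is finite at $\gamma\infty$. Up to a root of unity, its value there is
\[ (\rho(\gamma)w)_i^{24B\varphi(N)} \, (m^\sharp)^{12A\varphi(N)} = \Big( (m^\sharp)^{\tilde{c}/2} \, (\rho(\gamma)w)_i \Big)^{24B\varphi(N)}. \]
This value is integral by claim \ref{residue}, and so are its roots.
\end{proof}

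\begin{thm} \label{main}
Let $V$ be a positive chiral algebra of central charge $c$ and conductor $N$. For every $\gamma \in \SL_2(\Z)$, the matrix
\[ (m(\gamma)^\sharp)^{c/2} \, \rho(\gamma) \]
has integral entries. In particular, if $p^a$ is the exact power of a prime $p$ dividing $N$, then $\rho(\gamma)$ is $p$-integral for all $\gamma \in \Gamma_0(p^a)$.
\end{thm}

\begin{proof}
Since $V$ is positive and of CFT type, we have $h = 0$, $\tilde{c} = c$ and $w = e_0$. So claim \ref{leading} gives the assertion for the vacuum column of $\rho(\gamma)$. When $\gamma = U_y$, claim \ref{cosets}(iii) expresses $\rho(\gamma)$ as a combination of the integer matrices $F_i$, whose coefficients are the entries of that column. This proves the theorem for $U_y$. The general case follows from parts (i) and (ii) of claim \ref{cosets}.
\end{proof}

\section{The bundle $\EE_V$ over the moduli of elliptic curves, and $\K$-theory:} \label{integral}

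\medskip
\noindent
The stack $\MM$ is smooth over $\Z$ of relative dimension one, with geometrically connected fibers. The Tate curve defines a flat affine map $\iota : \Spec \Z((q)) \to \MM$.

\medskip
\noindent
Let $\VV_\C$ be the flat bundle on $\MM_\C$ with monodromy $\rho$. It is algebraic, because $\rho$ has finite image. Its global sections are the holomorphic maps $f : \hh \to \C^r$, meromorphic at $\infty$, with $f \circ \gamma = \rho(\gamma) f$. Its fiber at the Tate curve over $\C((q))$ is spanned by
\[ \Lambda = \bigoplus_i \, q^{h_i - c/24} \, \Z((q)) \, e_i. \]
The dual bundle $\VV_\C^\vee$ is the bundle of genus one conformal blocks. Here the dual basis vector $e_i^\vee$ is the trace function of $M_i$.

\begin{defn}
Let $\K(V)((q))$ be the free $\Z((q))$-module on the classes $[M_i]$. We identify it with the dual lattice $\Lambda^\vee$ by sending $[M_i]$ to $q^{c/24 - h_i} e_i^\vee$.
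\end{defn}

\noindent
This is the completed Grothendieck group of $V$-modules with a compatible action of the rotation circle, where the rotations of $M_i$ are generated by $L_0 - h_i$. For an affine algebra it is the completed group of positive energy representations of the loop group at the given level.

\medskip
\noindent
We need Katz's $q$-expansion principle \cite[\S 1.6]{Ka} for an arbitrary vector bundle.

\begin{claim} \label{qexp}
Let $\WW$ be a vector bundle on $\MM$. A section of $\WW_\C$ whose expansion at the Tate curve lies in $\iota^\ast \WW$ comes from a unique section of $\WW$.
\end{claim}

\begin{proof}
For an abelian group $A$, consider the expansion map
\[ H^0(\MM, \WW \otimes A) \longrightarrow \iota^\ast \WW \otimes_{\Z((q))} A((q)). \]
It is injective for $A = \Z$ and $A = \F_p$, since $\MM$ and $\MM_{\F_p}$ are reduced and irreducible and are dominated by the Tate curve. By taking extensions and then filtered unions, it is injective for all $A$. Now take $A = \C/\Z$.
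\end{proof}

\begin{thm} \label{bundle}
Let $V$ be a positive chiral algebra. There is a vector bundle $\EE_V$ on $\MM$, with an isomorphism from $\EE_V \otimes \C$ to the bundle of genus one conformal blocks of $V$, under which
\[ \iota^\ast \EE_V = \K(V)((q)). \]
It is unique up to a unique isomorphism. Furthermore, there is a unique map $\ch : \EE_V \to \OO_\MM$ whose $q$-expansion sends $[M_i]$ to $\sum_k \dim (M_i)_{h_i+k} \, q^k$.
\end{thm}

\begin{proof}
Uniqueness follows from claim \ref{qexp}, applied to the bundles of homomorphisms between two solutions. We shall construct a bundle $\VV$ with complexification $\VV_\C$ and with $\iota^\ast \VV = \Lambda$, and put $\EE_V = \VV^\vee$. The vector $\chi$ is then a section of $\VV$ by claim \ref{qexp}, and pairing with it defines $\ch$.

\medskip
\noindent
Let $\pi : Y \to \MM$ classify Drinfeld bases of the $n$-torsion. We use three standard facts.

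\begin{itemize}
\item The map $\pi$ is finite and flat. The group $\GL_2(\Z/n)$ acts on $Y$, and makes $\pi$ a torsor over $\Q$ \cite[Chapter 5]{KaM}.
\item The ring $\OO(Y_\Q)$ consists of the modular functions for $\Gamma(n)$ that are holomorphic on $\hh$ and have expansions over $\Q(\zeta_n)$. In the right action $f \mapsto f^g$ of $\GL_2(\Z/n)$, an element $\gamma \in \SL_2(\Z/n)$ acts by composition, and $\delta_u$ applies $\sigma_u$ to the coefficients \cite[Chapter 6]{Sm}.
\item Put $R = \Z[\zeta_n]((q^{1/n}))$. The subgroup generated by $T$ and the $\delta_u$ acts on $R$. The ring $\iota^\ast \pi_\ast \OO_Y$ is coinduced from this action. It is a product of copies of $R$ indexed by $\gamma \in \SL_2(\Z/n)/\langle T \rangle$, and the $\gamma$-component of a function $f$ is the expansion of $f \circ \gamma$ \cite[\S\S 10.8--10.9]{KaM}.
\end{itemize}

\noindent
Extend $\rho$ to $\GL_2(\Z/n)$ by $\rho(\gamma \delta_u) = \sigma_u(\rho(\gamma))$, and regard its entries as constant functions on $Y_\Q$. The last identity in theorem \ref{known}(c) says exactly that this is a cocycle: $\rho(gg') = \rho(g)^{g'} \rho(g')$. Choose an integer $k \geq c$, and put
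\[ \Phi = \big( \Delta^{\varphi(N)} / \Psi \big)^k. \]
This is a unit of $\OO(Y_\Q)$. We define $\VV$ to be the sheaf of local sections $f$ of $(\pi_\ast \OO_Y)^r \otimes \Q$ that satisfy
\begin{equation} \label{defV}
f^g = \rho(g) f \quad \mbox{for all } g \in \GL_2(\Z/n), \qquad \qquad \Phi f \in (\pi_\ast \OO_Y)^r.
\end{equation}

\noindent
Multiplication by $\Phi$ identifies $\VV$ with the kernel of the map of vector bundles
\[ (\pi_\ast \OO_Y)^r \longrightarrow \bigoplus_g \, (\pi_\ast \OO_Y)^r, \qquad F \longmapsto \Big( D \, \big( (\Phi^{-1}F)^g - \rho(g) \Phi^{-1} F \big) \Big)_g, \]
where $D$ is a positive integer that clears denominators. The stack $\MM$ is regular of dimension two. So the cokernel of this map has projective dimension at most two at every point, and the kernel $\VV$ is a vector bundle. Moreover, the description (\ref{defV}) commutes with flat base change.

\medskip
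\noindent
Over $\C$ the second condition in (\ref{defV}) is empty. The elements $\delta_u$ permute the components of $Y_\C$ simply transitively, so $f$ is determined by its restriction to the component $\Gamma(n) \backslash \hh$. There the first condition reads $f \circ \gamma = \rho(\gamma) f$. Thus $\VV \otimes \C = \VV_\C$.

\medskip
\noindent
Finally, pull back along $\iota$. A solution $f$ of the first condition is determined by its identity component $\lambda \in R^r \otimes \Q$. This component is arbitrary, subject to the conditions for $T$ and the $\delta_u$. These say that $\lambda_i$ involves only powers $q^j$ with $j \equiv h_i - c/24 \bmod \Z$, and that it has rational coefficients. In other words, $\lambda \in \Lambda \otimes \Q$. The $\gamma$-component of $f$ is $\rho(\gamma)\lambda$. By claim \ref{eta}, the $\gamma$-component of $\Phi$ is a unit of $R$ times the integer $(m(\gamma)^\sharp)^{12k\varphi(N)}$. So the second condition becomes
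\[ (m(\gamma)^\sharp)^{12k\varphi(N)} \, \rho(\gamma) \, \lambda \in R^r \quad \mbox{for all } \gamma \in \SL_2(\Z). \]
For $\gamma = 1$ this says that $\lambda \in \Lambda$. For every other $\gamma$ it then holds automatically, by theorem \ref{main}, since $12k\varphi(N) \geq c/2$. Hence $\iota^\ast \VV = \Lambda$.
\end{proof}

\begin{corr} \label{functorial}
Let $V$ and $V'$ be positive chiral algebras, with representations $\rho$ and $\rho'$. Then $\EE_{V \otimes V'} = \EE_V \otimes \EE_{V'}$. Every integer matrix $b$ with $b \rho = \rho' b$ induces a map $\EE_{V'} \to \EE_V$. If $\rho' = \overline{\rho}$ for some ordering of the modules, then $\EE_{V'} \cong \EE_V^\vee$.
\end{corr}

\begin{proof}
In each case there is an evident map of flat bundles over $\C$, and it respects the lattices at the Tate curve. For the matrix $b$, this is because $b_{ji} \neq 0$ forces $t_i = t'_j$. For the last statement, note that $\overline{\rho}$ is the dual of the unitary representation $\rho$. Now apply claim \ref{qexp}.
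\end{proof}

\begin{remark} \label{theories}
Let $E$ be an elliptic spectrum. Its elliptic curve gives a map $\Spec \pi_0 E \to \MM$, along which $\EE_V$ pulls back to a projective module $\EE_V(E)$ of rank $r$. Therefore
\[ E_V^\ast(X) = E^\ast(X) \otimes_{\pi_0 E} \EE_V(E) \]
is a cohomology theory in $X$, and $\ch$ maps it naturally to $E^\ast(X)$. For Tate $\K$-theory and finite $X$ it is $\K(V) \otimes \K^\ast(X)((q))$. This is the loop space theory of \cite{KM} with coefficients in the category of $V$-modules. The same definition applies to the height two Morava $E$-theory of a supersingular curve at any prime. Since $\MM[1/6]$ is the quotient of $\Spec \pi_\ast \TMF[1/6]$ by the multiplicative group, $\EE_V$ also defines a projective $\TMF[1/6]$-module.
\end{remark}

\section{Level $k$ representations of the loop group and $\EE_V$:} \label{LG}

\medskip
\noindent
Let $G$ be a simple, simply connected compact Lie group, with coroot lattice $Q^\vee$ and Weyl group $W$. Let $V$ be its affine chiral algebra at level $k > 0$. The irreducible $V$-modules are the irreducible positive energy representations of the loop group at level $k$.

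\medskip
\noindent
Tensoring the universal elliptic curve with $Q^\vee$ gives an abelian scheme over $\MM$. It carries Looijenga's ample line bundle $\LL$ (see \cite{A,D}). We trivialize $\LL$ along the zero section, and let $W$ act trivially on that trivialization. Let $\Theta_k$ be the sheaf of $W$-invariants in the direct image of $\LL^k$ on $\MM$. Its complexification is the sheaf of invariant theta functions that forms the coefficients of the theory in \cite{Ki}.

\begin{thm} \label{loop}
There is a canonical isomorphism $\EE_V \cong \Theta_k$ over $\MM$. It carries $\ch$ to restriction along the zero section.
\end{thm}

\begin{proof}
The direct image of $\LL^k$ is a vector bundle, by ampleness. So $\Theta_k$ is the kernel of a map of vector bundles. As in the proof of theorem \ref{bundle}, it is a vector bundle and commutes with flat base change.

\smallskip
\noindent
Over $\C$, the normalized Weyl--Kac characters $\chi_i(\tau,z)$ are a basis of the invariant theta functions of degree $k$. They transform under $\SL_2(\Z)$ by $\rho$ together with the automorphy factor of $\LL^k$ \cite[Chapter 13]{K}. So $e_i^\vee \mapsto \chi_i(\tau,z)$ identifies $\VV_\C^\vee$ with $\Theta_k \otimes \C$. At the Tate curve, Ando showed that the characters $q^{c/24-h_i}\chi_i(\tau,z)$ are a basis of the invariant sections over $\Z((q))$ \cite[Part II]{A}. The uniqueness in theorem \ref{bundle} now gives the isomorphism. Setting $z=0$ gives the last statement.
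\end{proof}

\begin{remark}
It follows that $\Theta_k$ depends only on the modular data of the loop group, in every characteristic. By corollary \ref{functorial}, any duality between the modular data of two such theories is a duality of theta functions over $\Z$. For the level-rank dualities of the unitary and symplectic groups, Lin and Yamashita have proved the finer statement in $\TMF$ \cite{LY}.
\end{remark}

\section{The size of the category $\CC_V$, and finite gauge groups:} \label{size}

\medskip
\noindent
We now take $\gamma = S$ in theorem \ref{main}.

\begin{thm} \label{bound}
Let $V$ be a positive chiral algebra of central charge $c$ and conductor $N$, with $r$ irreducible modules. Then $\dim \CC_V$ divides $(N^\sharp)^c$, and $r \leq (N^\sharp)^c$.
\end{thm}

\begin{proof}
Put $B = (N^\sharp)^c$. Since $m(S) = N$, theorem \ref{main} shows that each $B s_{0j}^2$ is integral. For $j=0$ this is the first assertion.

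\smallskip
\noindent
The numbers $s_{0j}$ are nonzero real elements of the abelian field $\Q(\zeta_n)$, so their squares are totally positive. Choose an integer $k \geq 1$ with $B^k \in \Z$. Then $B^k s_{0j}^{2k}$ is a totally positive algebraic integer in $\Q(\zeta_n)$, and its norm is at least $1$. So the geometric mean of the numbers $\sigma_u(s_{0j}^2)$, taken over $u \in (\Z/n)^\times$, is at least $1/B$. The same is then true of their arithmetic mean. But $\sum_j \sigma_u(s_{0j}^2) = 1$ for every $u$, because $s$ is unitary. Averaging over $u$ gives $1 \geq r/B$.
\end{proof}

\begin{corr} \label{finite}
Up to equivalence, only finitely many modular categories are of the form $\CC_V$ with $V$ positive and with $c$ and $N$ below given bounds.
\end{corr}

\begin{proof}
The rank is bounded by theorem \ref{bound}, and there are finitely many modular categories of each rank \cite{BNRW}.
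\end{proof}

\begin{example} \label{sharp}
Let $V$ be the algebra of the lattice $E_8$ with its form multiplied by $m$. Then $c = 8$, $N = m$ and $r = \dim \CC_V = m^8$. So the exponent $c$ cannot be lowered in either assertion of theorem \ref{bound}.

\smallskip
\noindent
Next let $V = V_L^+$, where $L$ is spanned by a vector of square length $2k$ and $k \geq 4$ is a power of two. Here $c=1$, and the conformal weights are
\[ 0, \quad 1, \quad k/4, \quad 1/16, \quad 9/16, \quad j^2/4k \quad (0 < j < k), \]
by \cite{DN}. So $V$ is positive and $N = 4k$. The global dimension is four times that of $V_L$ \cite{DRX}. Hence
\[ \dim \CC_V = 8k = (N^\sharp)^c. \]
The first assertion of theorem \ref{bound} is therefore an equality for all these algebras, and the factors $p^{1/(p-1)}$ cannot be dropped.
\end{example}

\medskip
\noindent
A chiral algebra is {\em holomorphic} if it is its only irreducible module. Gauging a finite symmetry group of such an algebra turns theorem \ref{bound} into an analog of Minkowski's bound for finite subgroups of $\GL_c(\Z)$.

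\begin{thm} \label{minkowski}
Let $H$ be a holomorphic chiral algebra of central charge $c$. Let $P$ be a finite $p$-group of automorphisms of $H$, of exponent $p^e$. Assume that for each $g \neq 1$ in $P$, the irreducible $g$-twisted $H$-module has positive conformal weight. Then
\[ |P| \leq p^{\, ce + c/(2p-2)}. \]
In particular, an elementary abelian $p$-group satisfying this assumption has rank at most $c + c/(2p-2)$.
\end{thm}

\begin{proof}
Since $P$ is solvable, the fixed point algebra $V = H^P$ is strongly rational \cite{CM}. Each irreducible $V$-module occurs in $H$ or in a twisted $H$-module \cite{DRX}, so $V$ is positive. By \cite{DNR}, the category $\CC_V$ is the Drinfeld center of the category of $P$-graded vector spaces twisted by some $3$-cocycle $\omega$. So $\dim \CC_V = |P|^2$.

\smallskip
\noindent
The order of the twist of this center is the least common multiple of the numbers $|C| \cdot \mathrm{ord}(\omega|_C)$, where $C$ runs over the cyclic subgroups of $P$ \cite{NS1}. Hence $N$ divides $p^{2e}$. By theorem \ref{bound}, the integer $|P|^2$ divides $p^{c(2e + 1/(p-1))}$.
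\end{proof}

\begin{example}
Let $L$ be the $E_8$ lattice with $p = 5$, or the Leech lattice with $p = 13$. In both cases the rank is $c = 2(p-1)$, and $L$ has an isometry of order $p$ that fixes no nonzero vector. It lifts to an automorphism $g$ of $V_L$ of order $p$, which normalizes the torus $\Hom(L,U(1))$ of automorphisms. For $e \geq 1$, let $P$ be generated by $g$ and the $p^e$-torsion of this torus. An element of $P$ outside the torus is conjugate under the torus to a power of $g$. So $P$ has exponent $p^e$.

\smallskip
\noindent
The twisted module of a nontrivial element of the torus has as its weight half the minimal square length in a nontrivial coset of $L$. The twisted modules of the other elements have weight $c(p+1)/24p$. So the assumption of theorem \ref{minkowski} holds. Since $|P| = p^{ce+1}$, the bound is attained for every $e$.
\end{example}

\section{A Frobenius theorem for chiral algebras:} \label{frob}

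\medskip
\noindent
Theorem \ref{main} also has consequences that do not mention the central charge. Let $V$ be a positive chiral algebra, and let $p$ be a prime. Write $N = p^a N'$ with $p \nmid N'$.

\begin{thm} \label{frobenius}
For every multiple $y$ of $p^a$, the number
\[ \frac{1}{\dim \CC_V} \sum_j d_j^2 \, \theta_j^{\, y} \]
is $p$-integral. So is the number
\[ \frac{1}{\dim \CC_V} \sum_{h_j \in \Z[1/p]} d_j^2. \]
\end{thm}

\begin{proof}
The vacuum entry of $\rho(U_{-y}) = s^{-1} t^y s$ is $\sum_j s_{0j}^2 t_j^y$. This is the first number times the root of unity $t_0^y$. It is $p$-integral by theorem \ref{main}, since $U_{-y} \in \Gamma_0(p^a)$. Now average over $y = p^a k$ with $0 \leq k < N'$. This preserves $p$-integrality. It retains exactly the terms with $\theta_j^{p^a} = 1$, which are those with $h_j \in \Z[1/p]$.
\end{proof}

\begin{remark}
Suppose that $\CC_V$ is the untwisted Drinfeld center of a finite group $G$. Then $\dim \CC_V = |G|^2$, and $\sum_j d_j^2 \theta_j^y$ is $|G|$ times the number of solutions of $g^y = 1$. For $y = p^a$, the theorem says that the number of $p$-elements of $G$ is divisible by the $p$-part of $|G|$. This is the case of the theorem of Frobenius recalled in the introduction.
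\end{remark}

\begin{corr}
If $p$ divides the denominator of some conformal weight of $V$, then some non-vacuum irreducible module has its conformal weight in $\Z[1/p]$.
\end{corr}

\begin{proof}
Otherwise $1/\dim \CC_V$ would be $p$-integral, by theorem \ref{frobenius}. But $p$ divides $N$, and $N$ divides $(\dim \CC_V)^3$ by \cite{E}.
\end{proof}

\noindent
Fix a prime $\mathfrak{p}$ of $\Z[\zeta_n]$ over $p$. As in Brauer's theory for finite groups, say that $M_j$ and $M_k$ lie in the same {\em block} if their characters of the fusion ring agree modulo $\mathfrak{p}$. This means that $s_{ij}/s_{0j} \equiv s_{ik}/s_{0k}$ for all $i$. These numbers are integral, being eigenvalues of the matrices $F_i$.

\begin{thm} \label{blocks}
If $M_j$ and $M_k$ lie in the same block, then $h_j - h_k \in \Z[1/p]$.
\end{thm}

\begin{proof}
Put $y = p^a$. By claim \ref{cosets}(iii) and theorem \ref{main}, we have $s^{-1}t^y s = \sum_i z_i F_i$ with $p$-integral coefficients $z_i \in \Q(\zeta_n)$. Conjugating by $s$ gives $t_j^y = \sum_i z_i \, s_{ij}/s_{0j}$, and likewise for $k$. So $t_j^y \equiv t_k^y$ modulo $\mathfrak{p}$. The quotient $(t_j/t_k)^y = (\theta_j/\theta_k)^y$ is a root of unity of order prime to $p$. It is therefore equal to $1$.
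\end{proof}

\section{Some comments on our construction:} \label{remarks}

\medskip
\noindent
Theorem \ref{bundle} produces a vector bundle on all of $\MM$, and with it a module over each elliptic spectrum. We have not lifted this bundle to a module over $\TMF$ itself at the primes $2$ and $3$. Such a lift, together with a lift of $\ch$, is what a description of $\TMF$ by field theories would lead one to expect. It is a finer statement than anything proved here.

\medskip
\noindent
Positivity enters only through the equality $w = e_0$ in the proof of theorem \ref{main}. Without it, claim \ref{leading} still controls the single vector $w$, with the effective central charge $\tilde{c}$ in place of $c$. We do not know whether theorem \ref{bundle} holds for every chiral algebra.

\medskip
\noindent
Finally, our results bear on the problem of realizing a given modular category $\CC$ by a chiral algebra. The category determines the central charge only modulo $8$. Theorem \ref{bound} gives a lower bound for its actual value in a positive realization: if $p^a$ exactly divides $N$, and $v$ is a valuation with $v(p) = 1$, then
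\[ c \; \geq \; \frac{v(\dim \CC)}{a + 1/(p-1)}. \]
Theorems \ref{frobenius} and \ref{blocks} are necessary conditions that can be read off from the modular data alone. We do not know whether they hold in every modular category. A unitary modular category that violated one of them would not be the category of modules of any positive chiral algebra.

\bigskip

\end{document}
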